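\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sC}{\mathsf{C}}

\title[Uniformity for hybrid orbits]{Uniformity for hybrid orbits in powers of the modular curve.}
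\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{tocdepth}{1}

\begin{abstract}
We prove that a subvariety of $Y(1)^n$, of any dimension, meets the hybrid orbit of a point of $Y(1)$ in a number of weakly special subvarieties which is bounded in terms of $n$ and the degree only. This answers a question of Mazur for powers of an arbitrary isogeny class.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For commutative algebraic groups, the Mordell-Lang conjecture is known in a uniform form. The number of cosets needed to describe the intersection of a subvariety with a subgroup of finite rank depends only on the dimension, the degree and the rank. See~\cite{ESS} for linear equations in tori and~\cite{DGH,Ku,GGK} for abelian varieties. The heights of the generators of the subgroup, and their field of definition, play no role.

For Shimura varieties, the analogue of the Mordell-Lang conjecture is the hybrid conjecture, which contains the Andr\'e-Oort and Andr\'e-Pink-Zannier conjectures. Richard and Yafaev proved it for Shimura varieties of abelian type~\cite{RY}. See~\cite{Pi,HP12} for earlier results in $Y(1)^n$ and~\cite{Ri} for a mixed version. These proofs rest on lower bounds for Galois orbits which depend on the base point of the orbit. We are concerned with removing this dependence.

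We identify $Y(1)$ with $\A^1$ through $j$, and denote the modular polynomials by $\Phi_M$. A \emph{weakly special} subvariety of $Y(1)^n$ is an irreducible component of a locus defined by equations $x_i=\text{constant}$ and $\Phi_M(x_i,x_k)=0$.

\begin{definition}
For $a\in\C$, let $\Sigma(a)\subseteq\C$ be the set of $j$-invariants of the elliptic curves which are isogenous to the curve of invariant $a$, or have complex multiplication.
\end{definition}

In the terminology of~\cite{RY}, the set $\Sigma(a)^n$ is the image in $Y(1)^n$ of the hybrid orbit of the point $a\in Y(1)$. For isogeny classes, the following is a question of Mazur, recorded in~\cite{FS}.

\begin{conjecture}\label{conj:Mazur}
For all $n,d\geq1$ there exists $c(n,d)$ with the following property. Let $V\subseteq Y(1)^n_\C$ be defined by equations of degree at most $d$, and let $a_1,\ldots,a_n\in\C$. Then
\[
V\cap\bigl(\Sigma(a_1)\times\cdots\times\Sigma(a_n)\bigr)
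\]
is contained in a union of at most $c(n,d)$ weakly special subvarieties contained in $V$.
\end{conjecture}

Freitag and Scanlon~\cite{FS} treated isogeny classes of transcendental invariants, using a differential equation satisfied by such a class. Their method does not apply to algebraic invariants. Our main result is the following.

\begin{theorem}\label{thm:main}
Conjecture~\ref{conj:Mazur} holds true for $a_1=\cdots=a_n$.
\end{theorem}

There is no assumption on the dimension of $V$, on its field of definition, or on the degree or height of $a_1$. We obtain a modular analogue of the theorem of Evertse, Schlickewei and Schmidt.

\begin{corollary}\label{cor:ESS}
Let $\alpha_1,\ldots,\alpha_n\in\C^\times$ and $\beta,a\in\C$. The equation
\[
\alpha_1x_1+\cdots+\alpha_nx_n=\beta
\]
has at most $c(n,1)$ solutions in pairwise distinct $x_1,\ldots,x_n\in\Sigma(a)$.
\end{corollary}

We do not prove Conjecture~\ref{conj:Mazur} for unrelated $a_i$. The restriction comes from Proposition~\ref{prop:sigma}. Our constant is not effective.

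Many points of $V$ in one orbit give an unlikely intersection in a power of $V$, so Theorem~\ref{thm:main} is a statement of Zilber-Pink type. The Zilber-Pink conjecture for $Y(1)^n$ follows from a conjecture on large Galois orbits~\cite{HP16}, and was recently proved for curves in $Y(1)^3$~\cite{Pa}. The obstacle in general is the possible existence of points whose height is larger than any power of their degree. We do not exclude these points. We show that they have so much Galois symmetry that Edixhoven's method~\cite{Ed} of intersecting a variety with a Hecke translate applies to them. Heights then take the place of the sizes of Galois orbits.

The symmetry comes from the winding quotient of $J_0(N)$, which has rank zero. The use of such quotients goes back to Mazur and Merel~\cite{Ma,Me}, and Parent~\cite{Par} combined them with Arakelov theory to bound heights of quadratic points. We use a very unbalanced approximate functional equation. Its long half has a favourable sign. Its short half is controlled by an interpolation argument in the tradition of the $G$-function method of Bombieri and Andr\'e~\cite{Bo,An}; compare the interpolated form of that method in~\cite{OAI,Pa}.

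\subsection*{Summary of the article}
In \S\ref{sec:sizes} we set up a formalism of polynomial sizes. In \S\ref{sec:NT} we estimate N\'eron-Tate pairings on $X_0(N)$, with errors polynomial in $N$. In \S\ref{sec:gcd} we show that two points of large height have small arithmetic intersection. Section~\ref{sec:conj} is the heart of the article: an isogeny whose degree is large compared with the degree of the field, and small compared with the height, is close to a Galois conjugation. In \S\ref{sec:indep} we deduce an algebraic independence property of isogenous invariants. In \S\ref{sec:proof} we combine this with the Pila-Zannier strategy and prove Theorem~\ref{thm:main}.

\section{Polynomial sizes}\label{sec:sizes}
\emph{All our estimates are needed only up to polynomial equivalence. We fix a language for this and recall the effective algebra that we use.}

\subsection{Sequences}
We fix a non-principal ultrafilter on $\mathbb{N}$. Unless they are called \emph{constant}, objects depend on an index in $\mathbb{N}$, which is omitted. An assertion is meant to hold for almost all indices. Implied constants in $\ll$ and $O(\cdot)$ do not depend on the index.

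Let $A,B$ be real quantities, replaced by $2$ if they are smaller than $2$. We write
\[
\begin{aligned}
A\preccurlyeq B&\quad\text{if } A\leq B^c\text{ for some constant }c,\\
A\lll B&\quad\text{if } A^c\leq B\text{ for every constant }c.
\end{aligned}
\]
Exactly one of $A\lll B$ and $B\preccurlyeq A$ holds. If $A\lll B$, there is $L$ with $A\lll L\lll B$. We denote by $\poly(B)$ any nonnegative quantity which is $\preccurlyeq B$.

Heights are absolute and logarithmic. Sums over the places of a number field are weighted accordingly.

\subsection{Effective elimination}
The \emph{size} of a polynomial over $\Q$ is the maximum of its degree and the affine height of its coefficients. An ideal, a subscheme or a rational map has size at most $s$ if it is given by polynomials of size at most $s$. The number of variables is always constant. We use the following standard facts, for data over $\Q$ of size at most $s$.

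\begin{itemize}
\item[(E1)] Degrees are $\preccurlyeq s$. Intersections, irreducible components, closures of images, blow-ups and saturations have size $\preccurlyeq s$. The exponents in a saturation or in the Nullstellensatz, and the sizes of the cofactors in an ideal membership, are $\preccurlyeq s$. The same bound holds for bases of Riemann-Roch spaces on a curve, and hence for a smooth model of the curve in $\PP^3$.
\item[(E2)] The size of a closed point is polynomially equivalent to the maximum of its degree and its height.
\item[(E3)] Let $m_{Y,v}\geq0$ be the Weil functions given by the equations of a closed subscheme $Y$ of a projective variety, and let $m_Y=\sum_vm_{Y,v}$. The usual relations between Weil functions hold up to errors $c_v\geq0$, depending only on the place of $\Q$ below $v$, with $\sum_vc_v\preccurlyeq s$. We mean the relations for sums, intersections, inclusions, inverse images and principal divisors.
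\end{itemize}

See~\cite{Sei} for the degrees, \cite{KPS} for the arithmetic B\'ezout inequality and Nullstellensatz, and~\cite{Sch} for curves. Assertion (E3) is the calculus of~\cite{Sil}, with the arithmetic Nullstellensatz in place of the usual one.

\begin{definition}
Let $B\to\infty$ and $p\in\Qb^k$. The \emph{$B$-locus} of $p$ is a $\Q$-irreducible subvariety of $\A^k$ which contains $p$, has size $\lll B$, and has minimal dimension with these properties.
\end{definition}

By (E1), the $B$-locus is contained in every $\Q$-subvariety of size $\lll B$ which contains $p$. By (E2), a coordinate is constant on its geometric components if and only if the corresponding coordinate of $p$ has degree and height $\lll B$.

\subsection{Isogenies}
For isogenous non-CM invariants $a,b$, let $\delta(a,b)$ be the degree of the cyclic isogeny between them. We put $\delta(a,b)=\infty$ if they are not isogenous. For isogenous algebraic $a,b$ we have
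\begin{equation}\label{eq:MW}
\begin{aligned}
h(b)&\ll 1+h(a)+\log\delta(a,b),\\
\delta(a,b)&\ll D^2(1+h(a)+\log D)^2,\qquad D=[\Q(a,b):\Q].
\end{aligned}
\end{equation}
The first bound follows from Faltings' isogeny inequality. The second is the Masser-W\"ustholz estimate, in the form of~\cite[Th.~1.4]{GR}. By Siegel's theorem, the discriminant and the height of a CM invariant are $\preccurlyeq$ its degree.

\section{N\'eron-Tate heights on modular curves}\label{sec:NT}
\emph{We give a form of Mumford's formula on $X_0(N)$ with errors polynomial in $N$.}

Let $N\to\infty$ with $4\mid N$. We write $X=X_0(N)$ and $Y=Y_0(N)$. Let $\cC$ be the reduced cuspidal divisor, $\Delta\subseteq X\times X$ the diagonal and $w$ the Fricke involution. We put $j_1=j$ and $j_2=j\circ w$.

Legendre's function, evaluated at $2\tau$, defines a map
\[
\lambda:X\to X_0(4)=\PP^1
\]
of degree $d_N\geq N/6$, unramified outside $\cC=\lambda^{-1}\{0,1,\infty\}$. We put $h(x)=h(\lambda(x))$. The polynomial $\Phi_N$ has size $\preccurlyeq N$ by~\cite{Co}. By (E1) we may embed $X$ in $\PP^3$, with size $\preccurlyeq N$, by four sections $\phi_i$ of $\cO(2\lambda^*\infty)$. In \S\S\ref{sec:NT}--\ref{sec:gcd}, the symbol $c_v$ denotes errors as in (E3) with $\sum c_v\preccurlyeq N$. They may change from line to line.

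Let $\xi=\lambda^*(\infty)/d_N$, and let
\[
B(x,y)=\langle x-\xi,\,y-\xi\rangle
\]
be given by the N\'eron-Tate pairing on $J_0(N)(\Qb)\otimes\R$. By the Manin-Drinfeld theorem, $B(x,c)=0$ for every cusp $c$.

\begin{proposition}\label{prop:NT}
For distinct $x,y\in Y(\Qb)$ we have
\begin{gather}
-m_\Delta(x,y)-\poly(N)\leq B(x,y)\leq\frac{h(x)+h(y)}{d_N}+\poly(N),\label{eq:NT1}\\
m_{\cC}(x)\leq N^{-1/3}h(x)+\poly(N),\label{eq:NT2}\\
B(x,x)\geq\tfrac12h(x)-\poly(N).\label{eq:NT3}
\end{gather}
\end{proposition}

Let $\mu_v$ be the probability measure on the analytification of $X$ at $v$ obtained by pulling back, under $\lambda$, the Fubini-Study measure or the Dirac mass at the Gauss point. Let $g_v(x,y)$ be its Green function. It has singularity $-\log|x-y|_v$ on the diagonal, and mean zero for $\mu_v$. We extend it linearly to divisors. For a rational function $f$ on $X$ and for $z\in\PP^1$ we have
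\begin{gather}
\log|f(x)|_v=-g_v(x,\operatorname{div}f)+\int\log|f|_v\,d\mu_v,\label{eq:PL}\\
g_v(x,\lambda^*z)=-\log\operatorname{dist}_v(\lambda(x),z)+\kappa_v.\label{eq:fibre}
\end{gather}
Here $\operatorname{dist}_v$ is the chordal distance, and $\kappa_v$ is an absolute constant which vanishes for finite $v$.

\begin{lemma}\label{lem:Green}
We have $-c_v\leq g_v\leq m_{\Delta,v}+c_v$.
\end{lemma}

\begin{proof}
We start with the lower bound. At a prime not dividing $N$, the function $g_v$ is the intersection multiplicity on the smooth model, so it is nonnegative.

At infinity we use Merkl's theorem, as proved in Bruin's appendix to~\cite{Ja}. It bounds $-g_v$ from above, polynomially in the parameters of an atlas and in the density of $\mu_v$ in the charts. For an \'etale cover of $Y(2)$, an atlas with parameters polynomial in the degree is given in~\cite[\S3.4]{Ja}. Its charts are roots of the $q$-parameters at the cusps, and in them $\mu_v$ has density $\poly(N)$.

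Let $v$ lie above a prime $p\mid N$. Choose $e\in\{3,4\}$ prime to $p$. Let $X'\to X$ be a connected cover obtained by extracting $e$-th roots of $\lambda$ and $1-\lambda$. It dominates the Fermat curve of exponent $e$, whose point above the Gauss point has positive genus. Hence the points of $X'$ above the Gauss point are vertices of the graph of the stable reduction of $X'$. The curve $X'$ has Belyi degree at most $16d_N$ and at most $16$ conjugates. Its stable discriminant, and therefore the total length of this graph, is $\poly(N)$ by~\cite[Th.~1.1.1]{Ja}. So the support of $\mu_v$ has diameter $\poly(N)$. The function $g_v(\cdot,y)$ has slopes at most $1$ and mean zero, and it takes its minimum on this support. The lower bound follows.

For the upper bound, apply~\eqref{eq:PL} to $f=\phi_i\phi_k(y)-\phi_k\phi_i(y)$. Its divisor is $y-2\lambda^*\infty$ plus an effective divisor of degree less than $2d_N$. By~\eqref{eq:fibre} and the lower bound,
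\[
\log|f(x)|_v\leq-g_v(x,y)+2\log^+|\lambda(x)|_v+2\log^+|\lambda(y)|_v+c_v.
\]
Taking the maximum over $i,k$ gives $g_v\leq m_{\Delta,v}+c_v$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:NT}]
N\'eron's local decomposition and~\eqref{eq:fibre} give
\begin{equation}\label{eq:Neron}
B(x,y)=-\sum_vg_v(x,y)+\frac{h(x)+h(y)}{d_N}+O(1).
\end{equation}
With Lemma~\ref{lem:Green} this proves~\eqref{eq:NT1}.

Let $e_c$ be the ramification index of $\lambda$ at the cusp $c$. Both $\sum_ce_cg_v(x,c)$ and $\sum_ce_cm_{\Delta,v}(x,c)$ agree, up to $c_v$, with the Weil function of $\lambda^*(0+1+\infty)$. So the upper bound in Lemma~\ref{lem:Green} implies $m_{\Delta,v}(x,c)\leq g_v(x,c)+c_v$. By~\eqref{eq:Neron} and $B(x,c)=0$, we get
\[
m_\cC(x)\leq \#\cC\cdot h(x)/d_N+\poly(N).
\]
As $\#\cC\leq N^{1/2+o(1)}$, this proves~\eqref{eq:NT2}.

Formula~\eqref{eq:Neron} also holds for $x=y$, by~\cite[\S5]{Gr}, if we put
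\[
g_v(x,x)=\lim_{y\to x}\bigl(g_v(x,y)+\log|\lambda(y)-\lambda(x)|_v\bigr).
\]
The zero divisor of $\lambda(y)-\lambda(x)$ is $\Delta+\Delta''$, where $\Delta''$ cuts out on $\Delta$ the ramification divisor $\mathcal R=\lambda^*(0+1+\infty)-\cC$. By Lemma~\ref{lem:Green} and (E3),
\[
g_v(x,x)\leq-m_{\mathcal R,v}(x)+2\log^+|\lambda(x)|_v+c_v.
\]
Summing, we obtain $B(x,x)\geq h(x)-m_\cC(x)-\poly(N)$. Now~\eqref{eq:NT3} follows from~\eqref{eq:NT2}.
\end{proof}

\section{Intersection of two points of large height}\label{sec:gcd}
\emph{Two nearby points of $X$ satisfy a transcendental relation which does not depend on $N$. We use it to construct an auxiliary polynomial of degree much smaller than $N$.}

\begin{theorem}\label{thm:gcd}
Let $x,y\in Y(\Qb)$ be distinct, with $N\lll h(x)$ and $h(y)\ll h(x)$. Assume that
\[
m_\Delta(x,y)\geq h(x)/K\quad\text{for some }K\lll N.
\]
Then, for some $M\lll N$,
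\[
\Phi_M(j_1(x),j_2(x))=0\quad\text{or}\quad\Phi_M(j_1(x),j_2(y))=0.
\]
\end{theorem}

The proof occupies this section. We write $h=h(x)$ and assume that the conclusion fails.

\subsection{Choice of places}
Let $w_v=m_{\Delta,v}(x,y)-m_{\cC,v}(x)$. By~\eqref{eq:NT2} we have $\sum_v\max(0,w_v)\geq h/2K$. We can thus choose signs in
\[
\lambda_1=\lambda^{\pm1},\qquad\lambda_2=(\lambda\circ w)^{\pm1}
\]
such that the places with $|\lambda_1(x)|_v\leq1$ and $|\lambda_2(x)|_v\leq1$ contribute at least $h/8K$ to this sum. Let $\cV$ be the set of those places at which moreover $w_v>c_v$. For any choice of errors with $\sum c_v\preccurlyeq N$, we have
\begin{equation}\label{eq:weight}
\sum_{v\in\cV}w_v\geq h/9K.
\end{equation}

\subsection{The formal relation}
Put $\ell=\log(\lambda/(1-\lambda))$ and $\partial=d/d\ell=\lambda(1-\lambda)\,d/d\lambda$. The inverse $\tau$ of Legendre's function has Schwarzian derivative $\{\tau,\ell\}=-\lambda(1-\lambda)/2$. It is therefore a ratio of two solutions of
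\begin{equation}\label{eq:ODE}
\partial^2\omega=\tfrac14\lambda(1-\lambda)\,\omega.
\end{equation}
Let $\omega$ now denote a column of two solutions with $\det(\omega,\partial\omega)=1$. For $\lambda'$ near $\lambda$ put $t=\exp(\ell'-\ell)-1$ and
\[
\sS(\lambda,t)=\det\bigl(\omega(\lambda),\omega(\lambda')\bigr),\qquad
\sC(\lambda,t)=\det\bigl(\omega(\lambda'),\partial\omega(\lambda)\bigr).
\]
Taylor's formula reads $\omega(\lambda')=\sum_i\binom{\partial}{i}\omega(\lambda)\,t^i$. So $\sS$ and $\sC$ belong to $\Q[\lambda][[t]]$, and their coefficients of $t^i$ have degree at most $i$ and size $\preccurlyeq i$.

Let $\ell_1,\ell_2$ correspond to $\lambda_1,\lambda_2$. We define rational functions
\[
\alpha=\frac{d\ell_2}{d\ell_1},\qquad\beta=\frac{d\alpha}{\alpha\,d\ell_1}
\]
on $X$, and rational functions $t,u$ on $X\times X$ by
\[
1+t=\exp(\ell_1(y)-\ell_1(x)),\qquad1+ut=\exp(\ell_2(y)-\ell_2(x)).
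\]
We write $\sS_1,\sC_1$ for the values of $\sS,\sC$ at $(\lambda_1,t)$, and $\sS_2,\sC_2$ for their values at $(\lambda_2,ut)$.

As functions of $y$ near $x$, the ratios $\rho_i=\sS_i/\sC_i$ are M\"obius transforms of the variable of the upper half plane. They agree with $\ell_i(y)-\ell_i(x)$ modulo terms of order three. Comparing $2$-jets, we find $\rho_2=\alpha\rho_1/(1-\beta\rho_1/2)$. So the series
\[
F=\sS_2\bigl(\sC_1-\tfrac12\beta\,\sS_1\bigr)-\alpha\,\sS_1\sC_2\ \in\ \Q[\lambda_1,\lambda_2,\alpha,\beta,u][[t]]
\]
vanishes on $X\times X$ near the diagonal. This series does not depend on $N$. Its coefficient of $t^i$ has degree at most $2i+1$. We denote by $F_T$ its truncation modulo $t^T$.

\begin{lemma}\label{lem:local}
The point $p=(\lambda_1(x),\lambda_2(x),\alpha(x),\beta(x),u,t)\in\Qb^6$ is well defined, has $t\neq0$, and has height $\ll h$. Let $T\lll N$. For suitable errors $c_v$ and all $v\in\cV$,
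\[
\log\|p\|_v\leq c_v,\quad\log|t|_v\leq-w_v+c_v,\quad\log|F_T(p)|_v\leq-Tw_v+c_v.
\]
\end{lemma}

\begin{proof}
As a section of $\Omega^1(\log\cC)$, the form $d\ell_i$ has divisor $\lambda_i^*\infty$. Hence $\operatorname{div}\alpha=\lambda_2^*\infty-\lambda_1^*\infty$, and the poles of $\beta$ are bounded by $\lambda_1^*\infty$.

Blow up the points $(c,c)$, for $c\in\cC$, in $X\times X$. Let $\Delta'$ be the strict transform of $\Delta$. Then $m_{\Delta',v}(x,y)\geq w_v-c_v$. Near a point of $\Delta'$ where $\lambda_1$ and $\lambda_2$ are finite, the six coordinates are regular, $t$ is a local equation of $\Delta'$, and $F_T$ is divisible by $t^T$. At a cusp with local parameter $q$, this follows from $1+t=(q'/q)^{\pm e}U(q')/U(q)$, where $U$ is a unit.

Let $\mathcal Z$ be the union of the polar divisors of these functions and of the components of $\operatorname{div}t$ other than $\Delta'$. It meets $\Delta'$ only where $\lambda_1$ or $\lambda_2$ is infinite. At the places under consideration, (E1) and (E3) thus give $\min(m_{\Delta',v},m_{\mathcal Z,v})\leq c_v$. After enlarging the errors which define $\cV$, we get $m_{\mathcal Z,v}(x,y)\leq c_v$ for $v\in\cV$. The three inequalities now follow from (E3).

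Since $\cV\neq\emptyset$ and $x\neq y$, we also get $t\neq0$. The bound for the height follows from the description of the poles of $\alpha$ and $\beta$, and from~\eqref{eq:MW}.
\end{proof}

\subsection{A multiplicity estimate}
Let $Z$ be the $N$-locus of $p$, of dimension $n$ and degree $d_Z\lll N$. Let $R=\Q[Z]$, and let $\overline R$ be its normalisation. The coordinate $\lambda_1$ is not constant on the geometric components of $Z$, because $N\lll h$. In particular $n\geq1$.

\begin{lemma}\label{lem:mult}
There is an integer $\nu\geq1$, with $\nu\lll N$, such that $\ord_{\mathfrak p}F\leq\nu$ for every prime divisor $\mathfrak p$ of $\overline R$ containing $t$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the smooth model of a generic linear curve section of a component of $Z_\C$. It contains a point generic in $Z$ over $\Q$, and a point $o$ above a general point of $\mathfrak p$. It is enough to bound $\ord_oF$.

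Let $\lambda_1',\lambda_2'$ be the rational functions on $\Gamma$ determined by $(\lambda_1,t)$ and $(\lambda_2,ut)$. Since $p\in Z$, none of $\lambda_1,\lambda_1',\lambda_2,\lambda_2'$ is identically $0$, $1$ or $\infty$, and $\alpha t\neq0$ on $\Gamma$. The series $F$ converges near $o$. It continues to the multivalued function
\[
F=\det\bigl(\theta,\omega(\lambda_1')\bigr),\qquad
\theta=-\sS_2\,\partial\omega(\lambda_1)-\bigl(\tfrac12\beta\,\sS_2+\alpha\,\sC_2\bigr)\omega(\lambda_1)\neq0.
\]

\emph{Suppose first that $F\neq0$ on $\Gamma$.} Its determinations span a space of dimension at most $16$. They are holomorphic outside $O(d_Z)$ points, and their local monodromy is quasi-unipotent. They have moderate growth, with orders of poles adding up to $O(d_Z)$. The genus of $\Gamma$ is at most $d_Z^2$. We apply Fuchs' relation to the differential equation which has this space as its solution space, as in~\cite{BB}. It shows that every exponent is $O(d_Z^2)$. So $\ord_oF\ll d_Z^2$.

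\emph{Suppose now that $F=0$ on $\Gamma$.} Let $G\leq SL_2^4$ be the connected algebraic monodromy group of $\omega(\lambda_1),\omega(\lambda_1'),\omega(\lambda_2),\omega(\lambda_2')$. Each projection of $G$ is trivial or surjective, and the first is surjective. By Goursat's lemma, $G$ is a product of diagonally embedded copies of $SL_2$. A flat isomorphism between two of these local systems with full monodromy, over a finite cover of $\Gamma$, is a multiple of an isogeny of the corresponding Legendre families~\cite[\S4.4]{De}.

If the first factor is linked to the third or the fourth, the corresponding two $j$-invariants map $\Gamma$ onto a modular curve of degree $O(d_Z)$. The modular equation then holds on $Z$, hence at $p$. The Legendre curve with parameter $\lambda_i$ is $2$-isogenous to the curve of invariant $j_i$. This gives the conclusion of Theorem~\ref{thm:gcd}, which we assumed to fail.

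Thus $G$ contains a subgroup $\{(g,g',1,1):g\in SL_2\}$, where $g'=1$ for all $g$, or $g'=\gamma g\gamma^{-1}$ for a fixed $\gamma$. Analytic continuation of $F=0$ gives $\det(g\theta,g'\omega(\lambda_1'))=0$ for all $g\in SL_2$. This is impossible if $g'=1$. In the second case, as $SL_2$ is doubly transitive on lines, it forces $\gamma$ to be scalar. Then $\omega(\lambda_1)$ and $\omega(\lambda_1')$ have the same monodromy on a finite cover. So the identity is a multiple of an isogeny, and it respects the Hodge lines. This means $\sS_1=0$. But $\sS_1=t+O(t^2)$ and $t\neq0$, a contradiction.
\end{proof}

\subsection{The auxiliary polynomial}
\begin{lemma}\label{lem:Siegel}
Let $L\lll N$ be a positive integer. There are integers $k,T\lll N$ with $T\geq Lk$, and polynomials $P,U,V$ of size $\lll N$, such that $\deg P\leq k$ and
\[
0\neq P=F_TV+t^{\lceil T/2\rceil}U\quad\text{in }R.
\]
\end{lemma}

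\begin{proof}
Put $R^{(T)}=R\cap t^T\overline R$. Let $B_j\subseteq R$ be spanned by the products of $t^i$, for $i\geq0$, with monomials of degree at most $j+2i$ in the other five variables. Then $F_TB_j\subseteq B_{j+1}$. The number
\[
b(j,T)=\dim B_j/(B_j\cap R^{(T)})
\]
is nondecreasing in $j$ and $T$. The standard bound for Hilbert functions gives $b(j,T)\ll d_Z(j+3T)^n$.

Let $T_0=Lk$, where $k$ will be chosen below. Consider $b_i=b(k+i,T_0+i\nu)$ for $0\leq i\leq T_0$. As $b_{T_0}\ll d_Z(\nu T_0)^n$, there is $i<T_0$ with
\[
b_{i+1}-b_i\ll d_Z\nu^nL^{n-1}k^{n-1}.
\]
Put $T=T_0+(i+1)\nu$. By Lemma~\ref{lem:mult}, if $F_Tf\in R^{(T)}$ then $f\in R^{(T-\nu)}$. Hence the image of $F_TB_{k+i}$ in $B_{k+i+1}/(B_{k+i+1}\cap R^{(T)})$ has codimension at most $b_{i+1}-b_i$.

The polynomials of degree at most $k$ span a subspace of $B_k$ of dimension at least $k^n/n!$. So, for a large enough $k\lll N$, this subspace contains a nonzero $P$ with $P-F_TV\in R^{(T)}$ for some $V$ of degree $\ll T$.

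Let $g\in R$ be a nonzero Jacobian minor, of order $6-n$, of the equations of $Z$. It has size $\lll N$ and satisfies $g\overline R\subseteq R$. By (E1), the $t$-power torsion of $R/gR$ is killed by $t^c$ for some $c\lll N$. If $f\in R^{(T)}$, then $gf=t^Tr$ with $r\in R$. So $t^cr\in gR$, and $f\in t^{T-c}R$. We may assume $k\geq2c$, and the required identity follows.

By (E1), this identity lifts to an identity between polynomials of degree $\lll N$, involving the equations of $Z$. It is a linear system in the unknown coefficients, of size $\lll N$. By Cramer's rule its solution space has a basis of height $\lll N$. One member of this basis has $P\neq0$ in $R$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:gcd}]
By the definition of $Z$, we have $P(p)\neq0$. For $v\in\cV$, Lemmas~\ref{lem:local} and~\ref{lem:Siegel} give
\[
\log|P(p)|_v\leq-\tfrac12Tw_v+c_v.
\]
At every place, $\log|P(p)|_v\leq k\log^+\|p\|_v+c_v$. The product formula and~\eqref{eq:weight} yield
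\[
Lkh/18K\leq O(kh)+\poly(N).
\]
This is false when $L$ is a large constant multiple of $K$.
\end{proof}

\section{Isogenies and Galois conjugation}\label{sec:conj}
\emph{We pair the sum of the conjugates of a point with its image under the winding operator.}

\begin{theorem}\label{thm:conj}
Let $a,b\in\Qb$ be isogenous non-CM invariants such that
\[
[\Q(a,b):\Q]\lll\delta(a,b)\lll h(a).
\]
Then there exists $\sigma\in\Gal(\Qb/\Q)$ such that $\delta(\sigma a,b)\lll\delta(a,b)$.
\end{theorem}

\subsection{The winding operator}
Let $\cO=\left(\begin{smallmatrix}\Z&\Z\\N\Z&\Z\end{smallmatrix}\right)$, and let $\cO_n$ be its subset of elements of determinant $n\geq1$. We consider the correspondences
\[
Z_n:\tau\mapsto\sum_{\gamma\in\Gamma_0(N)\backslash\cO_n}\gamma\tau
\]
on $X$. For $n$ prime to $N$ these are the usual Hecke correspondences. Each $Z_n$ is its own transpose and commutes with $w$. If $y$ occurs in $Z_nx$, then $j_i(y)$ and $j_i(x)$ are linked by an isogeny of degree $n$, for $i=1,2$.

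The degree of $Z_n$ is multiplicative in $n$. In $\cO\otimes\Z_p$, the elements with determinant divisible by $p^k$ have proportion at most $(k+1)p^{-k}$. Each coset of determinant $p^k$ has proportion at least $p^{-2k}/4$. Hence $\deg Z_{p^k}\leq4(k+1)p^k$, and
\begin{equation}\label{eq:degZ}
\deg Z_n\ll_\varepsilon n^{1+\varepsilon}.
\end{equation}

\begin{lemma}\label{lem:winding}
For $P\in J_0(N)(\Q)\otimes\R$ and $L>0$,
\begin{equation}\label{eq:AFE}
\sum_{n\geq1}\frac{e^{-2\pi n/L}}{n}\langle P,Z_nP\rangle=\sum_{n\geq1}\frac{e^{-2\pi nL/N}}{n}\langle P,wZ_nP\rangle.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Lambda(s)=(2\pi)^{-s}\Gamma(s)\sum_nZ_nn^{-s}$, acting on $S_2(\Gamma_0(N))$. Its matrix coefficients are the zeta integrals of~\cite[Th.~13.8]{GJ} for the characteristic function of $\cO\otimes\widehat\Z$. On the isotypic component of a newform $f$ of level dividing $N$, the function $\Lambda(s)$ is therefore the completed $L$-function of $f$ times an entire function. It is bounded in vertical strips.

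The order $\cO$ has index $N$ in $M_2(\Z)$, and its dual lattice is $w^{-1}\cO$, with $w=\left(\begin{smallmatrix}0&-1\\N&0\end{smallmatrix}\right)$. The archimedean root number is $-1$. So the functional equation reads
\[
\Lambda(s)=-N^{1-s}\,w\,\Lambda(2-s).
\]
By Mellin inversion,
\[
2\pi\Lambda(1)=\sum_n\frac1n\bigl(e^{-2\pi n/L}Z_n-e^{-2\pi nL/N}wZ_n\bigr)\in\operatorname{End}(J_0(N)_{\Qb})\otimes\R.
\]
This operator preserves the isotypic components of $J_0(N)$. It vanishes on those with $L(f,1)=0$, a condition which by Shimura's theorem is invariant under conjugation of $f$. The other components have finitely many rational points, by Kolyvagin-Logach\"ev and Kato~\cite{KL,Ka}. Hence $\Lambda(1)P=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:conj}}
After prolonging the cyclic isogeny by one of degree $4$, we may assume that $N=\delta(a,b)$ is divisible by $4$. Let $x\in Y$ be the point with $j_1(x)=a$ and $j_2(x)=b$. Let $x_1,\ldots,x_D$ be its conjugates over $\Q$. We have $D\lll N\lll h:=h(x)$. Put $\hat h=B(x,x)$. By~\eqref{eq:NT3} we have $\hat h\geq h/3$.

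Assume that the theorem fails. Then there is a constant $\eta>0$ such that
\begin{equation}\label{eq:far}
\delta(j_1(x_i),j_2(x_k))\geq N^\eta\quad\text{for all }i,k.
\end{equation}
Let $A=\max_{n\leq N}\deg Z_n/n$. By~\eqref{eq:degZ} we have $A\lll N$. We choose $L$ with
\[
DA\log N\lll L\lll N,
\]
and apply~\eqref{eq:AFE} to $P=\sum_i(x_i-\xi)$.

The operators $Z_n$ and $wZ_n$ have norm at most $\deg Z_n$, and $\langle P,P\rangle\leq D^2\hat h$. So the terms with $n>L^2$ on the left, and those with $n>N$ on the right, contribute $o(\hat h)$. The correspondences preserve cuspidal divisors. Hence
\[
\langle P,Z_nP\rangle=\sum_{i,k}\sum_{y\in Z_nx_k}B(x_i,y),
\]
and likewise for $wZ_n$. In the remaining terms $h(y)\ll h$, by~\eqref{eq:MW}.

\emph{The left-hand side.} The terms with $y=x_i$ are nonnegative, and those among them with $n=1$ contribute $(1-o(1))D\hat h$. Let $y\neq x_i$. We have $\delta(j_1(x_i),j_2(x_i))=N$, and $\delta(j_1(x_i),j_2(y))\geq N^\eta/L^2$ by~\eqref{eq:far}. Theorem~\ref{thm:gcd} therefore gives $m_\Delta(x_i,y)\leq h/L^4$. The total weight of these terms is at most $D^2AL^2\leq L^3$. By~\eqref{eq:NT1}, they contribute at least $-h/L-\poly(N)$. So the left-hand side is at least $(1-o(1))\hat h$.

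\emph{The right-hand side.} By the upper bound in~\eqref{eq:NT1}, the terms with $y\neq x_i$ contribute at most
\[
O\Bigl(D^2A\cdot\frac NL\cdot\frac hN\Bigr)+\poly(N)=o(\hat h).
\]
A term with $y=x_i$ comes from an isogeny of degree $n$ from $j_1(x_k)$ to $j_2(x_i)$. There is no complex multiplication. So, for given $i$ and $k$, we have $n=m^2\delta(j_1(x_k),j_2(x_i))$, with at most one term for each $m\geq1$. By~\eqref{eq:far}, these terms contribute $O(D^2N^{-\eta}\hat h)$. So the right-hand side is at most $o(\hat h)$.

This contradiction proves the theorem.\qed

\section{Independence of isogenous invariants}\label{sec:indep}
\emph{We find Galois automorphisms which act on a tuple as Hecke correspondences of controlled degree. Then we apply Edixhoven's argument to the locus of the tuple.}

We fix a non-CM invariant $a_0\in\Qb$, of height $H$, with $[\Q(a_0):\Q]\lll H$. In this section \emph{small} means $\lll H$. Let $\mathcal I$ be the isogeny class of $a_0$. By~\eqref{eq:MW}, elements $a,b\in\mathcal I$ of small degree satisfy
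\begin{equation}\label{eq:diam}
h(a)\asymp H,\qquad\delta(a,b)\leq H^3.
\end{equation}

\subsection{The Galois action on the isogeny class}
As in~\cite{El}, we identify $\mathcal I$ with the restricted product, over all primes $q$, of the sets of vertices of the trees of $q$-isogenies. Then $\delta(a,b)=\prod_qq^{d(a_q,b_q)}$. The stabiliser of $\mathcal I$ in $\Gal(\Qb/\Q)$ acts on each tree, with finite orbits. For a number field $K$, the set $\mathcal I\cap K$ is a product of subtrees.

Let $e\in\mathcal I\cap K$ be the invariant of a curve $E$ over $K$. Suppose that the subtree at $q$ contains three vertices at distance $k$ from $e_q$, in three distinct directions. Then $\Gal(\Qb/K)$ acts on $E[q^k]$ by scalars.

\begin{lemma}\label{lem:scalar}
Let $K$ have small degree, and let $E/K$ have invariant $e\in\mathcal I$. If $\Gal(\Qb/K)$ acts on $E[m]$ by scalars, then $m$ is small.
\end{lemma}

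\begin{proof}
Let $q\geq5$ be a prime factor of $m$. After an extension of bounded degree, $E$ is semistable at a place above $q$, with ramification index $r\ll[K:\Q]$. We use the description of inertia in~\cite[\S\S1.10--1.12]{Se}. In the ordinary and multiplicative cases, a scalar action requires $q-1\mid r$. In the supersingular case it requires $q+1\mid r$ if the Newton polygon of $[q]$ has one slope. If it has two slopes, one of them is $r_1/(q^2-q)$ with $0<r_1<r$, and a scalar action requires $q\mid r_1$. In all cases $q\ll[K:\Q]$.

If $m$ is not small, it therefore has a divisor $N$ with $[K:\Q]\lll N\lll H$. There are at least $N$ elements $b\in\mathcal I\cap K$ with $\delta(e,b)=N$. We apply Theorem~\ref{thm:conj} to the one which is farthest from the conjugates of $e$. We find $M\lll N$ such that each $b$ satisfies $\delta(\sigma e,b)\leq M$ for some $\sigma$. Hence $N\ll[K:\Q]M^2$, which is absurd.
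\end{proof}

We say that $\mathcal I$ is \emph{friable} if it contains $b,b'$ of small degree such that $\delta(b,b')$ is not small, while its largest prime factor is small.

\begin{proposition}\label{prop:sigma}
Assume that $\mathcal I$ is friable. Let $a_1,\ldots,a_l\in\mathcal I$ have small degree, with $l$ constant, and let $Q$ be small. Then there is $\sigma\in\Gal(\Qb/\Q)$ such that the $\delta(a_i,\sigma a_i)$ are all small, and one of them exceeds $Q$.
\end{proposition}

\begin{proof}
Let $K=\Q(a_1,\ldots,a_l,b,b')$. The stabiliser of $\mathcal I$ fixes a point $c_q$ of each tree, possibly the middle of an edge. For each $q$, let $e_q$ be one of the vertices $a_{i,q}$ at maximal distance from $c_q$. This defines an element $e\in\mathcal I\cap K$.

The integer $\delta(b,b')$ divides $\delta(e,b)\delta(e,b')$. So one of these two factors has a divisor $N$ with $Q[K:\Q]\lll N\lll H$, and there is $e'\in\mathcal I\cap K$ with $\delta(e,e')=N$. Theorem~\ref{thm:conj} gives $\sigma$ with $\delta(\sigma e,e')\lll N$. It stabilises $\mathcal I$, and
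\[
N^{1/2}\leq\delta(e,\sigma e)\leq N^2.
\]
As $\delta(e,\sigma e)\leq\prod_i\delta(a_i,\sigma a_i)$, one of the factors exceeds $Q$.

We now bound $\delta(a,\sigma a)$ for $a=a_i$. Let $2k_q=d(a_q,\sigma a_q)$. When $k_q>0$, let $z_q$ be the middle of the segment $[a_q,\sigma a_q]$. It is the projection of $c_q$ on this segment, and it is fixed by $\sigma$. By the choice of $e_q$, we have $d(z_q,e_q)\geq k_q$. There are two cases.
\begin{enumerate}
\item Seen from $z_q$, the vertex $e_q$ lies in the direction of $a_q$ or of $\sigma a_q$. Then $\sigma$ moves this direction, and $d(e_q,\sigma e_q)\geq2k_q$.
\item The vertices $a_q,\sigma a_q,e_q$ lie in three distinct directions from $z_q$, each at distance at least $k_q$.
\end{enumerate}
Let $m$ be the product of the $q^{k_q}$ over the primes of the second kind. The medians of $a_q,\sigma a_q,e_q$ define a curve over $K\cdot\sigma K$, on whose $m$-torsion Galois acts by scalars. By Lemma~\ref{lem:scalar}, $m$ is small. Hence $\delta(a,\sigma a)\leq N^2m^2$ is small.
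\end{proof}

\subsection{A Hecke criterion}
We denote by $T_M$ the correspondence $\Phi_M=0$. The following replaces the criterion of~\cite{Ed}. It makes no assumption on the prime factors of the levels.

\begin{lemma}\label{lem:Hecke}
Let $C,C'\subseteq Y(1)^2_\C$ be irreducible curves of degree at most $d$, and assume that $C$ is not weakly special. If $C\subseteq(T_{M_1}\times T_{M_2})(C')$, then $M_1\ll d^3$.
\end{lemma}

\begin{proof}
Write $x_i=j(\tau_i)$ locally on $C$. By the Schwarzian equation of $j$, the expression $\rho=\{\tau_2,\tau_1\}\,d\tau_1^2$ is a rational quadratic differential on $C$. It is nonzero, since otherwise $\tau_2$ is a M\"obius transform of $\tau_1$ and $C$ is weakly special~\cite{Pi}.

Put $z=\int\sqrt\rho$ and $I=\{\tau_1,z\}$. Then $I$ is a universal rational expression in $x_1$, $x_2$ and finitely many derivatives of $x_2$ with respect to $x_1$. So it is a rational function on $C$ of degree $\ll d^2$. It is not constant. Otherwise $\tau_1$ would be a M\"obius transform of $z$ or of an exponential $e^{\kappa z}$. As $z$ has monodromy $z\mapsto\pm z+c$, the monodromy of $\tau_1$ would be solvable, whereas it has finite index in $PSL_2(\Z)$.

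The curve $C'$ is not weakly special either, and carries a similar function $I'$. Let $C''\subseteq C\times C'$ be an irreducible curve which dominates $C$ and lies in the correspondence. On $C''$ each $\tau_i'$ is a M\"obius transform of $\tau_i$, so $I=I'$. Hence $C''\to C$ has degree at most $\deg I'\ll d^2$. But $x_1'$ has degree at least $M_1$ over $\C(x_1)$. Thus $M_1\ll d^3$.
\end{proof}

\begin{theorem}\label{thm:indep}
Assume that $\mathcal I$ is friable. Let $a\in\Sigma(a_0)^k$ have small degree, with $k$ constant. Then the geometric components of the $H$-locus of $a$ are weakly special.
\end{theorem}

\begin{proof}
Let $Z$ be this locus, and let $Z_0$ be a geometric component. The coordinates which are constant on $Z_0$ are exactly the CM ones.

Assume that $Z_0$ is not weakly special. Among the non-constant coordinates, keep one from each class of coordinates linked on $Z_0$ by modular equations. Those we keep are algebraically dependent. Let $x_1,\ldots,x_l$ be a minimal dependent subset, so that $l\geq2$. The closure $Z'\subseteq Y(1)^l$ of the projection of $Z$ is a hypersurface over $\Q$, of small size. Let $d$ be its degree.

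We apply Proposition~\ref{prop:sigma} to $a'=(a_1,\ldots,a_l)$, with $Q$ a large constant multiple of $d^3$. Put $M_i=\delta(a_i,\sigma a_i)$ and $T=\prod T_{M_i}$. We may assume $M_1>Q$. As $\sigma a'\in Z'$, we have $a'\in T(Z')$. The variety $T(Z')$ has small size. By the definition of $Z$,
\[
Z'\subseteq T(Z').
\]
Give generic values to $x_3,\ldots,x_l$, and let $C$ be a component of the resulting slice of $Z'$. By the choice of $x_1,\ldots,x_l$, this curve is not weakly special. It is contained in $(T_{M_1}\times T_{M_2})(C')$, where $C'$ is a component of another generic slice of $Z'$. This contradicts Lemma~\ref{lem:Hecke}.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}
\emph{A counterexample gives an unlikely intersection in a power of a hypersurface. We treat it by point counting if its degree is large, and by \S\ref{sec:indep} otherwise.}

\subsection{Reduction to generic sequences}
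Assume that Theorem~\ref{thm:main} fails for some $n$ and $d$. We choose a sequence of counterexamples $(V,a_1)$ which require more and more weakly special subvarieties. We view $V$ as a variety over the ultrapower ${}^*\C$, and $\Sigma=\Sigma(a_1)$ as an internal subset of ${}^*\C$.

The Zariski closure of $V\cap\Sigma^n$ has finitely many components. If all were weakly special, \L o\'s's theorem would bound the required number of subvarieties. So one component is not weakly special. We project it to a minimal set of coordinates, as in the proof of Theorem~\ref{thm:indep}, and change notation. We reach the following situation.
\begin{itemize}
\item We have $n\geq2$, and $V=\{f=0\}$ is an irreducible hypersurface over ${}^*\C$. The polynomial $f$ involves all variables and is not a multiple of a modular polynomial.
\item There is a Zariski dense internal subset $\Omega\subseteq V\cap\Sigma^n$. On $\Omega$, each coordinate is always CM or always non-CM.
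\end{itemize}
We normalise one coefficient of $f$ to be $1$. Let $k_0$ be the field generated by the coefficients, and $t_0$ its transcendence degree. A sequence $s_1,s_2,\ldots$ in $\Omega$ is \emph{generic} if, for every $r$, the point $(s_1,\ldots,s_r)$ is generic in $V^r$ over $k_0$. Generic sequences exist, because the ultrapower is $\aleph_1$-saturated.

Let $r$ be a constant larger than $t_0+n$ and than the number of monomials of degree at most $\deg f$. Put
\[
a=(s_1,\ldots,s_r)\in({}^*\C)^{rn},
\]
and let $W\subseteq Y(1)^{rn}$ be its Zariski closure over $\Q$. This is a constant variety, of dimension at most $rn-r+t_0$. No two coordinates of $a$ satisfy a modular equation of constant level. Any $r-1$ of the $s_i$ determine $f$, so each coordinate of $a$ is algebraic over the others.

From now on we regard $a$ again as a sequence of points of $W(\C)$.

\subsection{Two consequences of Ax-Schanuel}
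We use the Ax-Schanuel theorem for $j$ of Pila and Tsimerman~\cite{PT}, and its following uniform consequence.

\begin{theorem}[{\cite[Th.~7.1]{PT}, \cite[Th.~5.2]{As}}]\label{thm:weakZP}
Given $k$ and $d$, there is $M_0$ with the following property. Let $W'\subseteq Y(1)^k_\C$ be defined by equations of degree at most $d$, and let $S$ be a special subvariety. Let $A\subseteq W'\cap S$ be irreducible, without constant coordinate, and such that
\[
\dim A>\dim W'+\dim S-k.
\]
Then two coordinates satisfy on $A$ a modular equation of level at most $M_0$.
\end{theorem}

Let $A\subseteq W_\C$ be irreducible, of positive dimension, and pass through a conjugate of $a$. Let $S$ be the smallest weakly special subvariety containing $A$. We call $A$ \emph{exceptional} if one of the following holds.
\begin{enumerate}
\item[(i)] $A=S$.
\item[(ii)] There are non-CM coordinates, none of them is constant on $A$, and $\dim S\leq\dim A+n$.
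\end{enumerate}

\begin{lemma}\label{lem:exceptional}
There is no exceptional subvariety.
\end{lemma}

\begin{proof}
We may assume that $A$ passes through $a$. Let $I$ be the set of coordinates which are not constant on $A$. Let $W'\subseteq Y(1)^I$ be the fibre of $W$ obtained by giving the other coordinates their values at $a$.

Each coordinate is algebraic over the others at the generic point $a$ of $W$. So $\dim W'<|I|$. In case (ii), the set $I$ contains a coordinate of each $s_i$. The coordinates outside $I$ are then algebraically independent over $\Q$ in ${}^*\C$. So $W'$ is a generic fibre, and
\[
\dim W'\leq|I|-r+t_0<|I|-n.
\]
In both cases $\dim A>\dim W'+\dim S-|I|$. Theorem~\ref{thm:weakZP} gives a modular equation of constant level between two coordinates of $a$, a contradiction.
\end{proof}

If a coordinate of $a$ is a transcendental number, the Zariski closure of $a$ over $\Qb$ is a weakly special curve in $W$. This is excluded by Lemma~\ref{lem:exceptional}. So $a$ is a sequence of algebraic points. Its \emph{complexity} $N(a)$ is the maximum of the $\delta(a_i,a_k)$ for non-CM coordinates, and of the absolute discriminants of the CM coordinates. It tends to infinity, because the sequence is generic.

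\begin{lemma}\label{lem:count}
We have $[\Q(a):\Q]\lll N(a)$.
\end{lemma}

\begin{proof}
This is the argument of Habegger and Pila. Lift each conjugate of $a$ to a point $z$ of the standard fundamental domain. If there are non-CM coordinates, let $z_{i_0}$ be one of them, and write the others as $z_i=\gamma_iz_{i_0}$ with $\gamma_i\in GL_2(\Q)^+$. The $\gamma_i$ can be chosen of multiplicative height $\preccurlyeq N(a)$, by~\cite[Lem.~5.2]{HP12}. The real and imaginary parts of the CM coordinates $z_i$ have degree at most $2$ and multiplicative height $\preccurlyeq N(a)$. Let $y$ denote the tuple of all these parameters. The relations between $y$ and $z$, together with $j(z)\in W$, define a constant set, definable in $\R_{an,\exp}$.

Assume that $N(a)\preccurlyeq[\Q(a):\Q]$. By the semi-rational counting theorem~\cite[Cor.~7.2]{HP16}, this set contains a continuous arc $(y(t),z(t))$, real analytic in its interior, with the following properties: $y(t)$ is semi-algebraic, $z(t)$ is not constant, and $j(z(0))$ is a conjugate of $a$.

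Let $A\subseteq W_\C$ be the Zariski closure of $j(z(t))$, and let $S$ be as above. By Ax-Schanuel,
\[
\dim S+1\leq\dim A+\operatorname{trdeg}_\C\C(z(t)).
\]
This transcendence degree is at most $2$. It is $1$ if there is no non-CM coordinate, or if one of them is constant on the arc. So $A$ is exceptional, contrary to Lemma~\ref{lem:exceptional}.
\end{proof}

\subsection{End of the proof of Theorem~\ref{thm:main}}
By Lemma~\ref{lem:count} and Siegel's theorem, $s_1$ has a non-CM coordinate $a_0$. Let $H=h(a_0)$. By~\eqref{eq:MW} we have $N(a)\preccurlyeq\max(H,[\Q(a):\Q])$. So Lemma~\ref{lem:count} gives
\[
[\Q(s_1,\ldots,s_r):\Q]\lll H\quad\text{for every constant }r.
\]
We are in the setting of \S\ref{sec:indep}.

We first remove the large primes. Let $\varepsilon>0$ and $r$ be constants, and let $K=\Q(s_1,\ldots,s_r)$. By Lemma~\ref{lem:scalar}, the subtree of $\mathcal I\cap K$ at a prime $q>H^\varepsilon$ has no branch point. It is thus a segment, say of length $l_q$. By~\eqref{eq:diam}, we have $\sum l_q\leq3/\varepsilon$. So the projection of $\mathcal I\cap K$ to the product of these trees has at most $2^{3/\varepsilon}$ elements.

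This bound does not depend on $r$. Hence infinitely many $s_i$ have, coordinate by coordinate, the same projections at all primes $q>H^\varepsilon$. This holds for every $\varepsilon$. By saturation, and keeping $a_0$ and $H$ fixed, we can choose a new generic sequence $(s_i)$, of points of small degree, with the following property. For all $i,k$ and each non-CM coordinate $l$, the largest prime factor of
\begin{equation}\label{eq:steps}
\delta(s_{i,l},s_{k,l})
\end{equation}
is small.

We define $a$ and $W$ with this sequence. Let $A$ be a geometric component, passing through $a$, of the $H$-locus of $a$. Since $W$ is constant, $A\subseteq W_\C$. The coordinates which are constant on $A$ are exactly the CM ones. In particular $\dim A>0$.

Suppose that all the degrees~\eqref{eq:steps} are small. The corresponding modular equations have small size, so they hold on $A$. Then $A$ lies in a weakly special subvariety of dimension at most $n$, and it is exceptional of type (ii).

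Otherwise $\mathcal I$ is friable. By Theorem~\ref{thm:indep}, $A$ is weakly special, and it is exceptional of type (i).

Both cases contradict Lemma~\ref{lem:exceptional}. Theorem~\ref{thm:main} is proven.\qed

\subsection{Proof of Corollary~\ref{cor:ESS}}
Let $S$ be a weakly special subvariety of positive dimension contained in the hyperplane. It is enough to show that two coordinates coincide on $S$. If not, we obtain a relation
\[
\sum_{i\in I}\alpha_i\,j(r_i\tau+u_i)=\text{constant},
\]
where $I\neq\emptyset$ and the pairs $(r_i,u_i)\in\Q_{>0}\times\Q/\Z$ are distinct. Let $r$ be the least $r_i$. The function $\varphi(k)=\sum_{r_i=r}\alpha_ie^{2\pi\sqrt{-1}\,ku_i}$ is periodic and not identically zero. The Fourier coefficients of $j$ satisfy $\log c_k\sim4\pi\sqrt k$. So the coefficient of $q^{rk}$ on the left-hand side is $(\varphi(k)+o(1))c_k$. It is nonzero for infinitely many $k$, a contradiction.\qed

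\begin{thebibliography}{HP16}
\bibitem[An]{An} Y. Andr\'e, \emph{$G$-functions and geometry}, Vieweg, 1989.
\bibitem[As]{As} V. Aslanyan, \emph{Weak modular Zilber-Pink with derivatives}, Math. Ann. 383 (2022).
\bibitem[BB]{BB} D. Bertrand, F. Beukers, \emph{\'Equations diff\'erentielles lin\'eaires et majorations de multiplicit\'es}, Ann. Sci. \'ENS 18 (1985).
\bibitem[Bo]{Bo} E. Bombieri, \emph{On $G$-functions}, in Recent progress in analytic number theory, vol. 2, Academic Press, 1981.
\bibitem[Co]{Co} P. Cohen, \emph{On the coefficients of the transformation polynomials for the elliptic modular function}, Math. Proc. Cambridge Philos. Soc. 95 (1984).
\bibitem[De]{De} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).
\bibitem[DGH]{DGH} V. Dimitrov, Z. Gao, P. Habegger, \emph{Uniformity in Mordell-Lang for curves}, Ann. of Math. 194 (2021).
\bibitem[Ed]{Ed} B. Edixhoven, \emph{Special points on products of modular curves}, Duke Math. J. 126 (2005).
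\bibitem[El]{El} N. Elkies, \emph{On elliptic $K$-curves}, in Modular curves and abelian varieties, Birkh\"auser, 2004.
\bibitem[ESS]{ESS} J.-H. Evertse, H. P. Schlickewei, W. M. Schmidt, \emph{Linear equations in variables which lie in a multiplicative group}, Ann. of Math. 155 (2002).
\bibitem[FS]{FS} J. Freitag, T. Scanlon, \emph{Strong minimality and the $j$-function}, J. Eur. Math. Soc. 20 (2018).
\bibitem[GGK]{GGK} Z. Gao, T. Ge, L. K\"uhne, \emph{The uniform Mordell-Lang conjecture}, arXiv:2105.15085.
\bibitem[GR]{GR} \'E. Gaudron, G. R\'emond, \emph{Th\'eor\`eme des p\'eriodes et degr\'es minimaux d'isog\'enies}, Comment. Math. Helv. 89 (2014).
\bibitem[GJ]{GJ} R. Godement, H. Jacquet, \emph{Zeta functions of simple algebras}, Lecture Notes in Math. 260, Springer, 1972.
\bibitem[Gr]{Gr} B. Gross, \emph{Local heights on curves}, in Arithmetic geometry, Springer, 1986.
\bibitem[HP12]{HP12} P. Habegger, J. Pila, \emph{Some unlikely intersections beyond Andr\'e-Oort}, Compos. Math. 148 (2012).
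\bibitem[HP16]{HP16} P. Habegger, J. Pila, \emph{O-minimality and certain atypical intersections}, Ann. Sci. \'ENS 49 (2016).
\bibitem[Ja]{Ja} A. Javanpeykar, \emph{Polynomial bounds for Arakelov invariants of Belyi curves}, with an appendix by P. Bruin, Algebra Number Theory 8 (2014).
\bibitem[Ka]{Ka} K. Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque 295 (2004).
\bibitem[KL]{KL} V. Kolyvagin, D. Logach\"ev, \emph{Finiteness of the Shafarevich-Tate group and the group of rational points for some modular abelian varieties}, Leningrad Math. J. 1 (1990).
\bibitem[KPS]{KPS} T. Krick, L. M. Pardo, M. Sombra, \emph{Sharp estimates for the arithmetic Nullstellensatz}, Duke Math. J. 109 (2001).
\bibitem[K\"u]{Ku} L. K\"uhne, \emph{Equidistribution in families of abelian varieties and uniformity}, arXiv:2101.10272.
\bibitem[Ma]{Ma} B. Mazur, \emph{Rational isogenies of prime degree}, Invent. Math. 44 (1978).
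\bibitem[Me]{Me} L. Merel, \emph{Bornes pour la torsion des courbes elliptiques sur les corps de nombres}, Invent. Math. 124 (1996).
\bibitem[OAI]{OAI} OpenAI, \emph{Quaternionic division points on curves in the Siegel threefold}, preprint, 2026.
\bibitem[Pa]{Pa} G. Papas, \emph{The Zilber-Pink conjecture for curves in $Y(1)^3$}, arXiv:2611.39180.
\bibitem[Par]{Par} P. Parent, \emph{Heights on squares of modular curves}, Algebra Number Theory 12 (2018).
\bibitem[Pi]{Pi} J. Pila, \emph{O-minimality and the Andr\'e-Oort conjecture for $\C^n$}, Ann. of Math. 173 (2011).
\bibitem[PT]{PT} J. Pila, J. Tsimerman, \emph{Ax-Schanuel for the $j$-function}, Duke Math. J. 165 (2016).
\bibitem[Ri]{Ri} R. Richard, \emph{Pink and mixed Hybrid Conjecture for $\mathcal A_g$}, arXiv:2612.15064.
\bibitem[RY]{RY} R. Richard, A. Yafaev, \emph{Heights on `hybrid orbits' in Shimura varieties}, arXiv preprint, 2024.
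\bibitem[Sch]{Sch} W. M. Schmidt, \emph{Construction and estimation of bases in function fields}, J. Number Theory 39 (1991).
\bibitem[Sei]{Sei} A. Seidenberg, \emph{Constructions in algebra}, Trans. Amer. Math. Soc. 197 (1974).
\bibitem[Se]{Se} J.-P. Serre, \emph{Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques}, Invent. Math. 15 (1972).
\bibitem[Sil]{Sil} J. Silverman, \emph{Arithmetic distance functions and height functions in Diophantine geometry}, Math. Ann. 279 (1987).
\end{thebibliography}

\end{document}
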